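# Universality of the critical BBP transition for eigenvalues and eigenvectors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the joint law of the top eigenvalues and of their eigenvector overlaps in the critical BBP window is universal. The result covers deformed Wigner matrices, spiked sample covariance matrices and signal-plus-noise matrices, with any fixed number of spikes in arbitrary deterministic directions. It holds if and only if the entries satisfy $t^4\,\mathbb P(|\xi|>t)\to0$. The same limit appears for Wigner-type matrices with a general variance profile. The proof derives and solves a Stein identity for the resolvent on the scale of individual eigenvalues.

## 1. Introduction

### 1.1 Known results

For Gaussian matrices, the critical eigenvalue law was found in [BBP, P] in the complex case and in [Mo, BV] in the real case. Bykhovskaya, Gorin and Sodin [BGS] expressed it through their Airy–Green function, and predicted that it governs a much wider class of models. Multilevel limits are constructed in [LS]. The critical eigenvector law was found for the GUE in [BW]. Bao, Wang and Zhu [BWZ] obtained it for the GOE, the GUE and the rank-one Gaussian $\beta$-ensemble.

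For non-Gaussian matrices, the strongest results I know are the following.

* The papers [KY, BKYY] allow arbitrary spike directions, but their limit laws exclude the critical window.
* Inside the window, the moment method gives the eigenvalue law for symmetrically distributed sub-Gaussian entries. Féral and Péché [FP] treated special spikes. Liu and Zou [LZ] treat finite-rank deformations with stochastic variance profiles, which may be sparse, and a Wishart-type analogue.
* For i.i.d. Wigner matrices under the optimal tail condition, Kwak [K] proves that the Lanczos matrix started from one deterministic vector converges to the Dirichlet stochastic Airy operator. This includes the edge spectral measure of that vector. The rank-one case of model (W) below is closely related, and I claim no priority for that case.

What is new here is joint universality of critical eigenvalues and eigenvectors, in any rank and arbitrary directions, with no symmetry assumption on the entries. We prove it for the three classical models under a necessary and sufficient moment condition, and for general variance profiles under bounded moments.

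### 1.2 The limit

Let $\mathbb F=\mathbb R$ if $\beta=1$ and $\mathbb F=\mathbb C$ if $\beta=2$. Let $a_1>a_2>\cdots$ be the Airy$_\beta$ process. Let $g_j$ be standard Gaussian vectors in $\mathbb F^r$, independent of each other and of $(a_j)$. Define

$$\mathcal G(w)=\lim_{T\to\infty}\Big(\sum_{a_j>-T}\frac{g_jg_j^*}{w-a_j}-\frac2\pi\sqrt T\,I\Big),\qquad \mathfrak s(w)=\lim_{T\to\infty}\Big(\sum_{a_j>-T}\frac1{a_j-w}+\frac2\pi\sqrt T\Big).$$

For a self-adjoint $\Theta\in\mathbb F^{r\times r}$, let $\sigma_1>\sigma_2>\cdots$ be the zeros of $\det(\Theta-\mathcal G)$. Define $y_k$, up to a phase, by

$$\mathcal G(\sigma_k)y_k=\Theta y_k,\qquad -y_k^*\mathcal G'(\sigma_k)y_k=1 .$$

Lemma 4 justifies these definitions.

### 1.3 The classical models

Let $\xi$ have a fixed law with $\mathbb E\xi=0$ and $\mathbb E|\xi|^2=1$. Let $(u_a)$ and $(v_a)$ be deterministic orthonormal families over $\mathbb F$, of fixed size. Let the strengths $d_a$ lie in a compact subset of $(0,\infty)$. The vectors and strengths may depend on $N$.

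* **(W)** $Y=H+\sum d_au_au_a^*$. Here $\sqrt NH$ is an $N\times N$ Wigner matrix with off-diagonal law $\xi$ and i.i.d. centred diagonal entries of finite variance. It is real symmetric ($\beta=1$), or complex Hermitian with $\mathbb E\xi^2=0$ ($\beta=2$).
* **(C)** $Y=\Sigma^{1/2}XX^*\Sigma^{1/2}$ with $\Sigma=I+\sum d_au_au_a^*$.
* **(S)** $Y=(X+P)(X+P)^*$ with $P=\sum\sqrt{d_a}\,u_av_a^*$.

In (C) and (S), $\beta=1$ and $\sqrt NX$ is a real $p\times N$ matrix of independent copies of $\xi$. We assume that $\kappa=\sqrt{p/N}$ has a limit in $(0,\infty)$. The scaling constants are:

| model | $d_*$ | $\lambda_*$ | $\omega$ | $c_*$ |
|---|---|---|---|---|
| (W) | $1$ | $2$ | $N^{1/3}$ | $1$ |
| (C), (S) | $\kappa$ | $(1+\kappa)^2$ | $N^{1/3}(\kappa/(1+\kappa))^{2/3}$ | $1+\kappa$ |

Assume that $\omega(d_*/d_a-1)\to\theta_a\in[-\infty,\infty]$, with $\theta_a$ finite exactly for $a\le r$, where $r\ge1$. Put

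$$\Theta=\operatorname{diag}(\theta_1,\dots,\theta_r),\qquad U=(u_1,\dots,u_r),\qquad k_0=\#\{a:\theta_a=-\infty\}.$$

Let $\lambda_1(Y)\ge\lambda_2(Y)\ge\cdots$ have orthonormal eigenvectors $x_1,x_2,\dots$

**Theorem 1.** *Suppose that*

$$\lim_{t\to\infty}t^4\,\mathbb P(|\xi|>t)=0. \tag{1}$$

*Then in each of the three models, jointly for any finite set of $k\ge1$,*

$$\Big(\frac{\omega^2}{d_*}\big(\lambda_{k_0+k}(Y)-\lambda_*\big),\ \ c_*\omega\,U^*x_{k_0+k}x_{k_0+k}^*U\Big)\Longrightarrow(\sigma_k,\ y_ky_k^*).$$

*If (1) fails, $\lambda_{k_0+1}(Y)-\lambda_*$ does not even tend to $0$ in probability.*

Gaussian matrices are a special case. So $(\sigma_k)$ has the law found in [BV], and each diagonal entry of $y_ky_k^*$ has the law found in [BWZ]. The theorem also gives the joint law of the overlaps with all the critical spikes.

### 1.4 The general theorem

For $b\in\mathbb C^n$, write $[b]=\operatorname{diag}(b)$ and $\langle b\rangle=n^{-1}\sum b_i$. Products of vectors are entrywise. We write $X\prec Y$, or $X=O_\prec(Y)$, if $\mathbb P(|X|>n^\epsilon Y)\le n^{-D}$ for all $\epsilon,D>0$ and large $n$, uniformly in all parameters.

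Let $H=A+W$ be an $n\times n$ self-adjoint matrix over $\mathbb F$. The matrix $A$ is deterministic, diagonal and bounded. The entries $W_{ij}$, $i\le j$, are independent and centred. If $\beta=2$, we assume $\mathbb EW_{ij}^2=0$ for $i\ne j$. Put $S_{ij}=\mathbb E|W_{ij}|^2$ and $G(z)=(H-z)^{-1}$. Let $m(z)\in\mathbb C_+^n$ solve the Dyson equation

$$-1/m_i(z)=z-A_{ii}+(Sm(z))_i .$$

We make four assumptions, for some constants $c_0,C>0$ and a bounded real $E$.

**(A1) Entries.** $|W_{ij}|\le n^{-c_0}$, $S_{ij}\le C/n$ and $(S+S^2)_{ij}\ge c_0/n$. For $i\neq j$, $\mathbb E|W_{ij}|^4\prec n^{-2}$.

**(A2) Square-root edge.** For $\zeta\in\mathbb C_+$ with $|\zeta|\le2c_0$,
$$m(E+\zeta)=m+\alpha\varphi\sqrt\zeta+O(|\zeta|)\quad\text{in }\ell^\infty .$$
Here $m\in[-C,C]^n$, $\varphi\in[0,C]^n$, $\langle\varphi\rangle=1$ and $\alpha\asymp1$. We set
$$M=[m],\qquad \eta=(\alpha n)^{-2/3},\qquad \delta=(n\eta)^{-1}=\alpha\sqrt\eta\asymp n^{-1/3}.$$

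**(A3) Diagonal local law.** Fix $\epsilon>0$. For $|\operatorname{Re}z-E|\le c_0$ and $n^{-1+\epsilon}\le\operatorname{Im}z\le c_0$, the vector $e=\operatorname{diag}G(z)-m(z)$ satisfies
$$\|e\|_\infty\prec n^{-c_0}+(n\operatorname{Im}z)^{-1/2},\qquad|\langle e\rangle|+\|Se\|_\infty\prec(n\operatorname{Im}z)^{-1}.$$

**(A4) Unspiked edge universality.** The point process of the $\mu_j=(\lambda_j(H)-E)/\eta$ converges vaguely in law to the Airy$_\beta$ process.

For a deterministic $V\in\mathbb F^{n\times r}$ with $V^*[\varphi]V=I$, define

$$Z(w)=\delta^{-1}V^*\big(G(E+\eta w)-M\big)V,\qquad s(w)=(n\delta)^{-1}\operatorname{tr}\big(G(E+\eta w)-M\big).$$

**Theorem 2.** *Under (A1)–(A4), $(s,Z)\Rightarrow(\mathfrak s,-\mathcal G)$ locally uniformly on $\mathbb C\setminus\mathbb R$. The same conclusion holds in the following cases.*

*(i) Condition (1) holds, $H$ is the Wigner matrix in (W) or $H=\begin{pmatrix}0&X\\X^*&0\end{pmatrix}$, and $E$ is the rightmost edge.*

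*(ii) $H$ is of Wigner type: $S_{ij}\asymp1/n$ and $\mathbb E|\sqrt nW_{ij}|^k\le C_k$ for all $k$. The edge $E$ is regular: (A2) holds and $\operatorname{Im}m(x+i0)=0$ for $E<x<E+c_0$.*

Condition (A2) is the usual expansion at a regular edge; see [AEK].

**Theorem 3.** *In case (ii), let $E$ be the rightmost edge. Let $Y=H+VDV^*$, where $D\in\mathbb F^{r\times r}$ is deterministic and self-adjoint, and $\delta^{-1}(D^{-1}+V^*MV)\to\Theta$. Then, jointly for any finite set of $k$,*

$$\Big(\frac{\lambda_k(Y)-E}{\eta},\ \frac\delta\eta\,DV^*x_kx_k^*VD\Big)\Longrightarrow(\sigma_k,\ y_ky_k^*).$$

### 1.5 Method

Gaussianity of finitely many eigenvectors does not imply these results. The series $\mathcal G$ needs a divergent counterterm, and the $n^\epsilon$ loss in a local law is wider than the critical window. We show instead that $Z$ satisfies the Stein identity of a sum of Wishart-weighted poles, with the eigenvalues frozen. This determines the law of $Z$ given $s$, including the additive constant. A loop equation then determines the constant in $s$.

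Several ideas come from earlier work. Cumulant expansions were used for isotropic laws in [HKR], and to compute edge eigenvector laws directly in [HHW]. Loop equations remove $n^\epsilon$ losses in [BMP] and characterize eigenvalue limits in [BH]. Limits of random Herglotz functions are used in [AW, BGS]. The truncation in Section 7 follows [LY].

## 2. The limiting objects

A Herglotz function is a holomorphic function on $\mathbb C_+$, scalar or matrix-valued, with nonnegative imaginary part. We use two standard facts. A family of random Herglotz functions that is tight at one point is tight for locally uniform convergence. Such convergence implies vague convergence of the representing measures.

**Lemma 4.** *Almost surely:*

*(a) $\mathcal G$ and $\mathfrak s$ exist locally uniformly away from the $a_j$. As $R\to+\infty$, $\mathcal G(R)+\sqrt R\,I\to0$ and $\mathfrak s(iR)-\sqrt{iR}\to0$.*

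*(b) $\det(\Theta-\mathcal G)$ has a simple pole at every $a_j$. Its zeros are real, simple, bounded above and infinite in number. The residue of $(\Theta-\mathcal G)^{-1}$ at $\sigma_k$ is $y_ky_k^*$.*

*Proof.* (a) For a unit $y\in\mathbb F^r$, $y^*\mathcal Gy$ is the scalar Airy–Green function. For that function the claims are [BGS, Theorem 8.1, Proposition 8.3] and [BWZ, Proposition 1.5, Lemma 1.7]. Polarization gives them for $\mathcal G$.

Let $t_j=(3\pi j/2)^{2/3}$. By [BWZ, Lemma 4.1], $a_j+t_j=O(j^{1/5})$. So replacing $a_j$ by $-t_j$ in $\mathfrak s$ changes it by an absolutely convergent series. At $w=iR$ this series is $O(\sum j^{1/5}(R+j^{2/3})^{-2})=o(1)$. The remaining expression differs by $O(1/R)$ from
$$\lim_{T\to\infty}\frac1\pi\Big(2\sqrt T-\int_0^T\frac{\sqrt t\,dt}{t+w}\Big)=\sqrt w .$$

(b) Put $K=\Theta-\mathcal G$. Then $\operatorname{Im}K>0$ on $\mathbb C_+$, and $K'>0$ on $\mathbb R\setminus\{a_j\}$. So the zeros of $\det K$ are real, and the order of a zero is the dimension of the kernel. By (a), the zeros are bounded above.

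Delete the $j$th term of $K$ and evaluate at $a_j$. The determinant is a nonzero polynomial in $r$ of the other Gaussian vectors, so this matrix is a.s. invertible. The residue of $\det K$ at $a_j$ is therefore a nonzero quadratic form in $g_j$, and is a.s. nonzero. As $w$ increases, the number of negative eigenvalues of $K(w)$ rises by one at each pole and can fall only at zeros. Hence there are infinitely many zeros.

Let $K_l$ be $K$ with its first $l$ terms deleted. The zeros of $\det K_l$ are countable, and $K_l$ is independent of $g_l$. So a.s. $g_l\not\perp\ker K_l(w)$ at each such zero $w\notin\{a_j\}$, and then $\ker K_{l-1}(w)=\ker K_l(w)\cap g_l^\perp$.

If $\dim\ker K_{l-1}(w)\ge2$, then $w$ is such a zero, and so $\dim\ker K_l(w)=\dim\ker K_{l-1}(w)+1$. A multiple zero of $\det K$ would thus produce kernels of dimension greater than $r$. The zeros are therefore simple, and the residue formula follows from first-order perturbation theory. ∎

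## 3. Tools and a priori bounds

Sections 3–5 use only (A1)–(A3). The vectors $x,y,u,v$ are deterministic with Euclidean norm $O(1)$. The vector $b$ is deterministic with $\|b\|_\infty=O(1)$. The constant $c>0$ may decrease from line to line. All quantities we estimate are polynomially bounded and polynomially Lipschitz in $z$. So $\prec$ bounds hold simultaneously in $z$ and may be used under expectations.

### 3.1 Integration by parts

Fix $i,j$. For a function $f$ of $H$, let $f(h)$ be its value when $W_{ij}=\overline{W_{ji}}$ is replaced by $h$, with $|h|\le n^{-c_0}$. Primes denote real differentials in $h$. Let $\partial$ be the derivation with

$$\partial G=-G\big(e_je_i^*+\mathbf 1_{\beta=1}e_ie_j^*\big)G .$$

For $i\ne j$ this is $\partial/\partial W_{ji}$. Put $\operatorname{Err}_{ij}(f)=\mathbb E[W_{ij}f]-S_{ij}\mathbb E[\partial f]$. For $i\neq j$,

$$\operatorname{Err}_{ij}(f)=\mathbb E\big[W_{ij}\big(f(W_{ij})-f(0)-f'(0)W_{ij}\big)\big]-S_{ij}\mathbb E\big[\partial f(W_{ij})-\partial f(0)\big]. \tag{2}$$

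By (A1), $\mathbb E|W_{ij}|^k\prec n^{-k/2}$ for $k\le4$ and $i\ne j$. On the diagonal we only use $|\operatorname{Err}_{ii}(f)|\le Cn^{-1}\mathbb E\sup_h|f'|$.

Let $\Xi=(W+[S\operatorname{diag}G])G$. The definitions give the exact identity

$$\mathbb E[(\Xi y)_if]=\sum_jS_{ij}\,\mathbb E\big[(Gy)_j(\partial f-\mathbf 1_{\beta=1}G_{ji}f)\big]+\sum_j\operatorname{Err}_{ij}\big((Gy)_jf\big). \tag{3}$$

For $z_0\in\{z,E\}$, put $M_0=[m(z_0)]$ and $\rho=\operatorname{diag}(G-M_0)$. The Dyson equation gives

$$G-M_0=(z-z_0)M_0G-M_0\Xi+M_0[S\rho]G. \tag{4}$$

We will often sum over $i$ first, using

$$\sum_i\bar x_iS_{ij}e_i^*=n^{-1}x^{(j)*},\qquad x^{(j)}=(nS_{ij}x_i)_i,\qquad\|x^{(j)}\|\le C. \tag{5}$$

Finally, suppose the four entries of $G$ with indices in $\{i,j\}$ are $o(n^{c_0})$. Then the resolvent identity gives, for every $y$ and $h$,

$$|(G(h)y)_i|+|(G(h)y)_j|\asymp|(Gy)_i|+|(Gy)_j|. \tag{6}$$

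### 3.2 A weak isotropic law

**Lemma 5.** *Let $z=E+\eta w$, with $w$ in a compact subset of $\mathbb C\setminus\mathbb R$, and let $\rho=\operatorname{diag}(G-M)$. Then*

$$x^*(G-M)y\prec n^{-c},\qquad\|Gx\|^2\prec n\delta^2,\qquad|\langle\rho\rangle|+\|S\rho\|_\infty\prec\delta,\qquad\mathbb E|\rho_i|^2\prec\delta^2 .$$

*Proof.* First let $z$ lie in the domain of (A3). Put $\nu=n^{-\min(c_0,\epsilon/2)}$ and $\Lambda=\nu^{-1/10}$. Suppose that $x^*G(z)y\prec\Lambda$ for all $x,y$. We claim that
$$T:=x^*\big(G-[m(z)]\big)y\prec\nu^{1/6}.$$

The Ward identity $\|Gy\|^2=\operatorname{Im}(y^*Gy)/\operatorname{Im}z$ gives $\|Gy\|\prec\sqrt n\,\nu\Lambda$. For $k\ge2$, let $f=T^{k-1}\bar T^k$ and $T_+=|T|+\nu\Lambda^2$. By (6), $T(h)\prec T_+\prec\Lambda$ for all $h$.

Expand the first factor of $\mathbb E[Tf]$ by (4), with $z_0=z$. By (5) and (A3), the last term of (4) contributes $O_\prec(\nu\Lambda)$ to $T$. Apply (3) to the term containing $\Xi$.

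Apart from deterministic weights, each term in the first sum of (3) has exactly one factor depending on $i$, and that factor is a resolvent entry. Summing over $i$ by (5), and then over $j$, gives $O_\prec(\nu\Lambda^4\,\mathbb ET_+^{2k-3})$.

For the errors, (6) gives
$$\big((Gy)_jf\big)''\prec\big(|(Gy)_i|+|(Gy)_j|\big)\Lambda^4T_+^{2k-3},$$
and the same bound holds for the first derivative. Also
$$n^{-3/2}\sum_{ij}|x_i|\big(|(Gy)_i|+|(Gy)_j|\big)+n^{-1}\sum_i|x_i||(Gy)_i|\le Cn^{-1/2}\|Gy\|.$$
Altogether, $\mathbb E|T|^{2k}\prec\nu\Lambda^5\,\mathbb ET_+^{2k-3}$. Since $\nu\Lambda^5=\nu^{1/2}$, Hölder's and Markov's inequalities prove the claim.

The hypothesis of the claim holds when $\operatorname{Im}z=c_0$. Wherever it holds, the claim improves it to $x^*G(z)y\prec1$. The function $t\mapsto t\operatorname{Im}x^*G(\operatorname{Re}z+it)x$ is increasing, so the Ward identity gives
$$\partial_t\,x^*G(\operatorname{Re}z+it)y\prec t^{-2}\operatorname{Im}z\qquad(t\le\operatorname{Im}z).$$
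Integrating, we recover the hypothesis down to height $\Lambda^{-1}\operatorname{Im}z$. A bounded number of steps covers the domain. With (A2), this proves the first bound. The third follows directly from (A2) and (A3).

Taking $\operatorname{Im}z=n^{-1+\epsilon}$ for every $\epsilon$ shows that each unit eigenvector with eigenvalue within $c_0$ of $E$ has squared overlap $O_\prec(1/n)$ with $x$. At $z=E+\eta w$, therefore,
$$\|Gx\|^2\prec1+n^{-1}\|G\|_{HS}^2=1+\frac{\operatorname{Im}\langle\rho\rangle}{\eta\operatorname{Im}w}\prec n\delta^2 .$$

For the last bound, use Schur's formula
$$1/G_{ii}=A_{ii}+W_{ii}-z-\sum_{k,l\ne i}W_{ik}G^{(i)}_{kl}W_{li},\qquad G^{(i)}_{kl}=G_{kl}-G_{ki}G_{il}/G_{ii}.$$
The Dyson equation gives $|m_i|\asymp1$. Given the minor, the quadratic form has mean $(Sm)_i+O_\prec(\delta)$ and variance $O_\prec(n^{-2}\|G^{(i)}\|_{HS}^2)=O_\prec(\delta^2)$. Compare with $1/m_i=A_{ii}-E-(Sm)_i$. ∎

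From now on $z=E+\eta w$ and $\rho=\operatorname{diag}(G-M)$.

**Restoring an entry.** Formula (2) produces bounds in terms of quantities evaluated at $h=0$, which are independent of $W_{ij}$. At the cost of a factor $2$, we may restrict the expectation of such a nonnegative quantity to the event $|W_{ij}|\le Cn^{-1/2}$. On that event, $x^*Gy$ differs from its value at $h=0$ by $O_\prec(n^{-1/2})$. So, in upper bounds for expectations, factors $\delta+|x^*Gy|$ evaluated at $h=0$ may be replaced by their true values.

### 3.3 Stability

Comparing coefficients of $\sqrt\zeta$ in the Dyson equation gives $\varphi=m^2S\varphi$. By (A1), it follows that $\varphi_i\asymp1$. Put $\ell=S\varphi=\varphi/m^2$.

**Lemma 6.** *For every $b$ there is $\hat b$ with $\|\hat b\|_\infty\le C\|b\|_\infty$ and $b-\langle b\varphi\rangle=\hat b-S(m^2\hat b)$.*

*Proof.* The matrix $\mathsf P_{ij}=S_{ij}m_j^2\ell_j/\ell_i$ is stochastic. Its invariant measure is proportional to $\varphi\ell$, and $f=(b-\langle b\varphi\rangle)/\ell$ has mean zero for that measure. The entries of $\mathsf Q=(\mathsf P+\mathsf P^2)/2$ are at least $c/n$. By Doeblin's theorem, $\|\mathsf Q^kf\|_\infty$ decays geometrically, uniformly in $n$. Since $1-\mathsf Q=(1-\mathsf P)(1+\mathsf P/2)$, we may take $\hat b=\ell\cdot(1+\mathsf P/2)\sum_{k\ge0}\mathsf Q^kf$. ∎

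## 4. The trace

**Lemma 7.** *(a) $\mathbb E|\langle b\rho\rangle-\langle b\varphi\rangle\langle\rho\rangle|^2\prec\delta^3$.*

*(b) For all large $R$, $\limsup_n\mathbb E|s(iR)-\sqrt{iR}|\le CR^{-1/2}$, with $C$ independent of $R$.*

*Proof.* Suppose that $\mathbb E|F|\prec1$ and $\sup_h(|F'|+|F''|)\prec\delta$ for all $i,j$. For $i\ne j$, every term of $G_{ji}''$ contains an off-diagonal entry. Hence
$$(G_{ji}F)''(h)\prec(1+|F(0)|)\big(\delta+|h|+|G_{ij}(0)|+|G_{ji}(0)|\big).$$
Use (2), restore the entry, and note that $n^{-2}\sum|G_{ij}|\prec\delta$. Then (3) gives

$$\mathbb E[\langle b\operatorname{diag}\Xi\rangle F]=\frac1n\sum_{ij}b_iS_{ij}\,\mathbb E\big[G_{ji}(\partial F-\mathbf 1_{\beta=1}G_{ji}F)\big]+O_\prec(n^{-1/2}\delta). \tag{7}$$

The diagonal errors contribute $O_\prec(1/n)$ and are included. In particular, the left side is $O_\prec(\delta^2)$.

By Lemma 5 and (6), the first two derivatives of any $\delta^{-1}\langle b\rho\rangle$ are $O_\prec(\delta)$. The diagonal of (4), with $z_0=E$, reads

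$$\rho-m^2S\rho=\eta w\,m(m+\rho)-m\operatorname{diag}\Xi+m\rho\,S\rho. \tag{8}$$

(a) Let $T=\langle b\rho\rangle-\langle b\varphi\rangle\langle\rho\rangle$. By Lemma 6 and (8),
$$T=\langle\hat b(\rho-m^2S\rho)\rangle=-\langle\hat bm\operatorname{diag}\Xi\rangle+O_\prec\big(\eta+\delta\langle|\rho|\rangle\big).$$
Multiply by $F=\bar T/\delta$, which satisfies $\mathbb E|F|^2\prec1$. Then (7) gives $\delta^{-1}\mathbb E|T|^2\prec\delta^2$.

(b) Pairing (8) with $\ell$ annihilates the left side, so
$$\langle\ell m\operatorname{diag}\Xi\rangle=\eta w\big(1+\langle\ell m\rho\rangle\big)+\langle\ell m\rho\,S\rho\rangle .$$
The vector $m(z)-m$ satisfies the same equation with $\Xi=0$. Inserting (A2) there gives $\langle\ell^2m\varphi\rangle=-\alpha^{-2}$.

Part (a), with $b_j=nS_{ij}$, gives

$$\mathbb E|(S\rho)_i-\ell_i\langle\rho\rangle|^2\prec\delta^3. \tag{9}$$

By (9), Lemma 5 and (a) again, $\langle\ell m\rho\,S\rho\rangle=-\alpha^{-2}\langle\rho\rangle^2$ up to an error with $L^1$ norm $O_\prec(\delta^{5/2})$. With $\Pi=s(w)^2-w$, we obtain
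$$\eta^{-1}\langle\ell m\operatorname{diag}\Xi\rangle=-\Pi+o_{L^1}(1).$$

Take $w=iR$ and $F=\bar\Pi(1+|\Pi|^2)^{-1/2}$ in (7). The following relations have no $n^\epsilon$ loss:
$$\|G\|_{HS}^2=n^2\delta^2\,\frac{\operatorname{Im}s}R,\qquad\eta\|G^2\|_{HS}\le\frac{\|G\|_{HS}}R,\qquad|\partial F|\le C|s|\,\eta\big(|(G^2)_{ij}|+|(G^2)_{ji}|\big).$$
Since $\Pi F\ge|\Pi|-1$ and $|s|^2\le|\Pi|+R$, the Cauchy–Schwarz inequality yields
$$\mathbb E|\Pi|\le1+C\,\mathbb E\Big[\frac{|s|}R+\frac{|s|^2}{R^2}\Big]+o(1)\le C+\frac{C}{R^2}\,\mathbb E|\Pi|+o(1).$$
So $\limsup_n\mathbb E|\Pi|\le C$ for large $R$. Finally, $\operatorname{Im}s>0$ implies $|s+\sqrt{iR}|\ge\sqrt{R/2}$. ∎

## 5. The Stein identity

Call $F=e^L$ *admissible* if $|F|\le1$ for every self-adjoint $H$ over $\mathbb F$, and

$$L=\sum_k\operatorname{tr}\big(B_kZ(w_k)\big)+\int s\,d\tau .$$

Here the sum is finite, $w_k\notin\mathbb R$, and $\tau$ is a complex measure with compact support in $\mathbb C\setminus\mathbb R$. If $\beta=1$, we require $B_k=B_k^{\mathsf T}$. These data do not depend on $n$. Our estimates are uniform when the $B_k$ and the total variation of $\tau$ are bounded and all spectral parameters lie in a fixed compact set. Put
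$$Z(w,\tilde w)=(n\delta^2)^{-1}V^*G(E+\eta w)G(E+\eta\tilde w)V .$$

**Proposition 8.** *For admissible $F$, locally uniformly in $w\in\mathbb C\setminus\mathbb R$,*

$$\mathbb E\Big[\Big(Z(w)-s(w)I-\frac2\beta\sum_kB_kZ(w,w_k)\Big)F\Big]=O(n^{-c}).$$

### 5.1 Error bounds

Let $\gamma_i=\delta+\sum|(G(\tilde z)v)_i|$. The sum runs over the columns of $V$ and the vectors $u,y$ in use, and over the finitely many spectral parameters attached to them, with their conjugates. For small $c$, Lemma 5 shows that $\gamma_i\prec1$, and that $\gamma_i\prec n^{-c}$ outside a deterministic set of $O(n^{2c})$ indices. Together with $\|Gv\|^2\prec n\delta^2$, this gives

$$\begin{gathered}\sum_j\gamma_j\prec n\delta,\qquad\sum_j\gamma_j^2\prec n\delta^2,\qquad\sum_j\gamma_j^3\prec n^{1-c}\delta^2,\\ \sum_i|x_i|\gamma_i\prec n^{1/2}\delta,\qquad\sum_i|x_i|\gamma_i^2\prec n^{1/2-c}\delta .\end{gathered} \tag{10}$$

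For a fixed pair $i,j$, put
$$P=\delta^{-1}\gamma_i\gamma_j,\qquad Q_0=\delta^{-1}(\gamma_i^2+\gamma_j^2),\qquad Q=P^2+Q_0 .$$
Note that $\delta\le P\le Q$.

Evaluate these quantities at $h=0$ for the moment. The bounds $s',s''\prec\delta$ and (6) give $L'(0)\prec P$ and $L''(h)\prec Q_0$. Since $\operatorname{Re}L\le0$,
$$F(h)-F(0)\prec\min\big(1,\ |h|P+|h|^2Q_0\big)\le|h|\big(P+\sqrt{Q_0}\big).$$
As $F'=L'F$, it follows that $F'(h)-F'(0)\prec|h|Q$. The minimum with $1$ is what controls rare large entries.

Suppose that $\psi(0)\prec\psi_0$, $\psi'(h)\prec\psi_1$ and $\psi''(h)\prec\psi_2$, where the $\psi_k$ are polynomials in $\gamma_i,\gamma_j$ with nonnegative deterministic coefficients. The product rule gives
$$(\psi F)'(h)-(\psi F)'(0)\prec|h|(\psi_2+\psi_1P+\psi_0Q)+|h|^2\psi_1Q .$$
Insert this in (2) and restore the entry. We obtain

$$\begin{aligned}\operatorname{Err}_{ij}(\psi F)&\prec n^{-3/2}\,\mathbb E\big[\psi_2+\psi_1(P+n^{-1/2}Q)+\psi_0Q\big]\qquad(i\ne j),\\ \operatorname{Err}_{ii}(\psi F)&\prec(n\delta)^{-1}\,\mathbb E[\psi_0+\psi_1].\end{aligned} \tag{11}$$

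### 5.2 A two-resolvent estimate

**Lemma 9.** *Let $\tilde G=G(E+\eta\tilde w)$ and let $F$ be admissible. Then*
$$\mathbb E\big[u^*\tilde G\big([b]-\langle b\varphi\rangle I\big)Gy\,F\big]=O(n^{1-c}\delta^2).$$

*Proof.* By (4), Lemma 5 and $n\delta^3\asymp1$,
$$u^*\tilde G[\hat b]Gy=-\sum_i\hat b_im_i(u^*\tilde Ge_i)(\Xi y)_i+O_\prec(1).$$
Apply (3) with $f=(u^*\tilde Ge_i)F$. We have
$$\partial f-\mathbf 1_{\beta=1}G_{ji}f=-(u^*\tilde Ge_j)\tilde G_{ii}F+O_\prec\big(\gamma_i(|G_{ji}|+|\tilde G_{ji}|+P)\big).$$
Since $\tilde G_{ii}=m_i+O_\prec(n^{-c})$, the first term contributes
$$\mathbb E\big[u^*\tilde G[S(m^2\hat b)]Gy\,F\big]+O(n^{1-c}\delta^2).$$
The second contributes $O_\prec(n\delta^3)$, by (10) and $\|G\|_{HS}+\|\tilde G\|_{HS}\prec n\delta$.

In (11), take $\psi_0=\gamma_i\gamma_j$ and $\psi_1=\psi_2=\gamma_i^2+\gamma_j^2$. The bracket is then $O_\prec(Q)$, and $n^{-3/2}\sum_{ij}Q\prec n^{1/2}\delta$. The diagonal errors sum to $O_\prec(\delta)$. All these errors are $O(n^{1-c}\delta^2)$, and Lemma 6 completes the proof. ∎

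### 5.3 Proof of Proposition 8

Let $v_1,\dots,v_r$ be the columns of $V$. Fix $a,a'$, and put $x=Mv_a$ and $y=v_{a'}$.

**Step 1: reduction to $\Xi$.** By (4),
$$\delta Z_{aa'}=-x^*\Xi y+x^*[S\rho]My+x^*[S\rho](G-M)y+O_\prec(\eta).$$
By (9) and $m^2\ell=\varphi$, the second term equals $\langle\rho\rangle\,v_a^*[\varphi]v_{a'}=\delta s\,I_{aa'}$, with $L^1$ error $O_\prec(\delta^{3/2})$. By (5), the third term equals $n^{-1}\sum_j\rho_j\,x^{(j)*}(G-M)y$, which is $O_\prec(n^{-c}\langle|\rho|\rangle)$. Therefore

$$\mathbb E[(Z-sI)_{aa'}F]=-\delta^{-1}\mathbb E[x^*\Xi y\,F]+O(n^{-c}). \tag{12}$$

We expand the right side by (3), with $f=F$.

**Step 2: the first sum in (3).** In each term, sum over $i$ using (5).

The term containing $G_{ji}$ is $O_\prec\big(n^{-1}\sum_j\gamma_j(|x_j|+n^{-c})\big)=O_\prec(n^{-c}\delta)$.

Next, $\partial s=-\eta\big((G^2)_{ij}+\mathbf 1_{\beta=1}(G^2)_{ji}\big)$ gives $\sum_i\bar x_iS_{ij}\partial s\prec\delta/n$. So the derivatives of $s$ contribute $O_\prec(\delta^2)$. In this sense the eigenvalues are frozen.

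It remains to differentiate $Z$. With $\tilde G=G(E+\eta w_k)$,
$$\partial\operatorname{tr}\big(B_kZ(w_k)\big)=-\frac2{\beta\delta}\sum_{l,l'}(\tilde Gv_l)_i\,(B_k)_{ll'}\,(v_{l'}^*\tilde Ge_j).$$
For $\beta=1$ this uses the symmetry of $B_k$ and $\tilde G$. By Lemma 5,
$$\sum_i\bar x_iS_{ij}(\tilde Gv_l)_i=\frac{b_j+O_\prec(n^{-c})}n,\qquad b_j=n\sum_iS_{ij}m_i^2\,\overline{v_a(i)}\,v_l(i).$$
The vector $b$ is bounded, and $\langle b\varphi\rangle=v_a^*[\varphi]v_l=I_{al}$. By (10) and Lemma 9, the first sum in (3) therefore contributes
$$-\frac{2\delta}\beta\sum_k\mathbb E\big[(B_kZ(w,w_k))_{aa'}F\big]+O(n^{-c}\delta)$$
to $\mathbb E[x^*\Xi y\,F]$.

**Step 3: the errors.** It remains to show that
$$\sum_{ij}\bar x_i\operatorname{Err}_{ij}(\psi F)=O(n^{-c}\delta),\qquad\psi=(Gy)_j .$$
By (10) and (11), the diagonal terms sum to $O_\prec(n^{-1/2})$.

Let $i\ne j$. The only term of $\psi''$ with no factor $G_{ij}$ or $G_{ji}$ is $(|h|^2)''\,G_{ii}G_{jj}\psi$. We therefore split
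$$\psi(h)=\tilde\psi(h)+m_im_j|h|^2\psi(0).$$
For $\tilde\psi$, we may take $\psi_0=\gamma_j$, $\psi_1=\gamma_i+\gamma_j$ and $\psi_2=n^{-c}(\gamma_i+\gamma_j)$. The bracket in (11) is then $O_\prec$ of
$$n^{-c}(\gamma_i+\gamma_j)+\frac{\gamma_i^2\gamma_j+\gamma_i\gamma_j^2+\gamma_j^3}\delta+\frac{\gamma_i^2\gamma_j^3}{\delta^2}+n^{-1/2}\Big(\frac{\gamma_i\gamma_j^2}{\delta^2}+\frac{\gamma_i}\delta\Big).$$
Multiply by $n^{-3/2}|x_i|$ and sum, using (10) and $\sum|x_i|\le C\sqrt n$. The first three groups give $O_\prec(n^{-c}\delta)$, and the last gives $O_\prec(n^{-1/2})$.

For the other part of $\psi$, put $k_{ij}=\mathbb E[W_{ij}|W_{ij}|^2]\prec n^{-3/2}$. We have $F'\prec Q$, and $\partial|h|^2$ has mean zero at $h=W_{ij}$. Hence
$$\begin{aligned}\operatorname{Err}_{ij}\big(|h|^2\psi(0)F\big)&=k_{ij}\,\mathbb E[\psi(0)F(0)]+O_\prec\big(n^{-2}\,\mathbb E[\gamma_jQ]\big)\\&=k_{ij}\,\mathbb E[(Gy)_jF]+O_\prec\big(n^{-2}\,\mathbb E[\gamma_i+\gamma_j+\gamma_jQ]\big).\end{aligned}$$
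With weights $|x_i|$, these error terms sum to $O_\prec(n^{-1/2}\delta)$. The main terms sum to $\mathbb E[\tilde x^*Gy\,F]$, where
$$\overline{\tilde x_j}=m_j\sum_{i\ne j}\bar x_im_ik_{ij}.$$
The vector $\tilde x$ is deterministic and $\|\tilde x\|\prec n^{-1/2}$. So this expectation is $O_\prec(n^{-1/2})$, by Lemma 5. Since $n^{-1/2}\asymp n^{-1/6}\delta$, the proposition follows from (12). ∎

## 6. Proof of Theorem 2 under (A1)–(A4)

**Convergence of $s$.** The function
$$s(w)=\sum_j\frac1{\mu_j-w}-\frac{\langle m\rangle}\delta$$
is Herglotz, and it is tight by Lemma 7(b). By (A4), the representing measure of any subsequential limit is an Airy process. That limit therefore equals $\mathfrak s(w)+c_1+c_2w$, with random real $c_1,c_2$. Lemmas 4(a) and 7(b) give $c_1+ic_2R\to0$ in probability as $R\to\infty$. So $c_1=c_2=0$, and $s\Rightarrow\mathfrak s$.

**Test functions.** Let
$$B(x)=\sum_k\frac{B_k}{x-w_k},$$
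where the finite list $(w_k,B_k)$ is invariant under $(w,B)\mapsto(\bar w,B^*)$. If $\beta=1$, take the $B_k$ symmetric. Then $B(x)$ is self-adjoint over $\mathbb F$ for real $x$. Let $f$ be a scalar function of the same form. For $0\le t\le1$, define

$$J_t=B\Big(I-\frac{2it}\beta B\Big)^{-1},\qquad f_t=if+\frac\beta2\operatorname{tr}\Big[\log\Big(I-\frac{2it}\beta B\Big)-\log\Big(I-\frac{2i}\beta B\Big)\Big].$$

On $\mathbb R\cup\{\infty\}$, the spectrum of $I-2itB/\beta$ lies on the line $\operatorname{Re}=1$. So these functions are holomorphic on a neighbourhood of $\mathbb R\cup\{\infty\}$ that does not depend on $t$. They vanish at $\infty$.

Let $\Gamma$ consist of two positively oriented loops, one in each half-plane, enclosing the complement of that neighbourhood. For a matrix function $J$ and a scalar function $q$ of this kind, put
$$Z\{J\}=\frac1{2\pi i}\oint_\Gamma\operatorname{tr}(JZ)\,dw,\qquad s\{q\}=\frac1{2\pi i}\oint_\Gamma qs\,dw .$$
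Write $J_\infty=\lim_{x\to\infty}xJ(x)$, and define $q_\infty$ likewise. Let $\Omega_j=nV^*\phi_j\phi_j^*V$, where the $\phi_j$ are the unit eigenvectors of $H$. Cauchy's formula gives

$$Z\{J\}=\sum_j\operatorname{tr}\big(J(\mu_j)\Omega_j\big)-\frac{\operatorname{tr}(J_\infty V^*MV)}\delta,\qquad s\{q\}=\sum_jq(\mu_j)-\frac{q_\infty\langle m\rangle}\delta. \tag{13}$$

Every real-linear functional of finitely many values of $(s,Z)$ has the form $Z\{B\}+s\{f\}$.

**Solving the Stein identity.** Let
$$F_t=\exp\big(itZ\{B\}+s\{f_t\}\big).$$
The quantity $Z\{B\}$ is real, $\operatorname{Re}f_t\le0$ on $\mathbb R$, and $(f_t)_\infty$ is purely imaginary. By (13), $|F_t|\le1$. So $F_t$ is admissible, with coefficients $itB_k$.

Multiply the identity of Proposition 8 by $J_t(w)$, take the trace, and integrate over $\Gamma$. Since
$$Z(w,w_k)=\sum_j\frac{\Omega_j}{(\mu_j-w)(\mu_j-w_k)}$$
and $(J_tB)_\infty=0$, we get
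$$\mathbb E\Big[\Big(Z\{J_t\}-\frac{2it}\beta Z\{J_tB\}-s\{\operatorname{tr}J_t\}\Big)F_t\Big]=O(n^{-c}).$$
The first two terms combine to $Z\{B\}$. Also $\partial_tf_t=-i\operatorname{tr}J_t$. The display therefore says that $\frac d{dt}\mathbb EF_t=O(n^{-c})$. Hence

$$\mathbb E\exp\big(iZ\{B\}+is\{f\}\big)=\mathbb E\exp\big(s\{f_0\}\big)+O(n^{-c})\longrightarrow\mathbb E\exp\big(\mathfrak s\{f_0\}\big). \tag{14}$$

For a standard Gaussian $g\in\mathbb F^r$ and real $x$, we have $\mathbb E\,e^{ig^*B(x)g+if(x)}=e^{f_0(x)}$. Moreover, $(f_0)_\infty=i\operatorname{tr}B_\infty+if_\infty$. Condition on the Airy points, and let $T\to\infty$ in the definitions of $\mathcal G$ and $\mathfrak s$. By bounded convergence, the limit in (14) equals $\mathbb E\exp(-i\mathcal G\{B\}+i\mathfrak s\{f\})$.

This proves finite-dimensional convergence. Since $s$ and $Z$ are Herglotz, the convergence is locally uniform. ∎

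## 7. Cases (i) and (ii) of Theorem 2

### 7.1 Published inputs

We use the following results on unspiked matrices.

1. Under (1), for every $k$ the $k$ largest rescaled eigenvalues in case (i) converge jointly to the Airy points. See [LY, Theorem 1.2] and [DY, Theorem 2.7, Remark 2.9].
2. Suppose the entries in case (i) are instead bounded by $n^{-c_0}$, and the normalized off-diagonal entries have third moment $O(1)$ and fourth moment $O(\log n)$. Then the bounds on $\|e\|_\infty$ and $\langle e\rangle$ in (A3) hold. See [LY, Lemma 3.1, Theorem 3.6] and [DY, §3.2]. The paper [LY] writes out the real case and notes that the complex case is analogous.
3. In case (ii), (A3) and (A4) follow from the entrywise and averaged local laws, band rigidity and edge universality in [AEKS, §2].

In input 2, the bound on $Se$ follows from the bound on $\langle e\rangle$. For Wigner matrices, $(Se)_i=\langle e\rangle+O_\prec(1/n)$. In the rectangular case, the traces of the two diagonal blocks differ by $(N-p)/z$, both for $G$ and for $[m(z)]$.

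In case (i), the explicit solution of the Dyson equation satisfies (A2). For Wigner matrices, $E=2$, $m=-1$, $\varphi=1$ and $\alpha=1$, up to negligible $O(1/n)$ corrections from the diagonal variance. In the rectangular case, $n=p+N$ and $E=1+\kappa$. The vectors $m$ and $\varphi$ are constant on the two blocks, with

$$m=\Big(-\frac1\kappa,\,-1\Big),\qquad\varphi=\Big(\frac n{2p},\,\frac n{2N}\Big),\qquad\eta=\frac\kappa{2(1+\kappa)\omega^2},\qquad\delta\varphi=\frac{(\kappa^{-1},\,\kappa)}{(1+\kappa)\omega}. \tag{15}$$

### 7.2 Truncation

In case (ii), condition each entry on $|W_{ij}|\le n^{-1/4}$, then restore its mean and covariance. For every $D$, this changes $H$ by $O(n^{-D})$ with probability $1-O(n^{-D})$. The new matrix is again of Wigner type and satisfies (A1), so Section 6 applies.

In case (i), put $\varsigma=1/100$. Call an entry *large* if its normalized value exceeds $n^{1/2-\varsigma}$ in modulus. Form $H^\flat$ by replacing each large entry by an independent copy conditioned not to be large. Then $H^\flat$ is independent of the positions of the large entries.

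Form $H^\circ$ by centring the entries of $H^\flat$, and then restoring the covariance of each off-diagonal entry by a real-linear map. By (1), the subtracted mean matrix has norm $O(n^{-1+3\varsigma})$, and the map is $I+O(n^{-1+2\varsigma})$. The matrix Bernstein inequality then gives $\|H^\flat-H^\circ\|\prec n^{-1+3\varsigma}$. The matrix $H^\circ$ satisfies the hypotheses of input 2, and hence (A1)–(A3).

Fix $w\notin\mathbb R$. Since $n^{-1+3\varsigma}\ll\eta$, the resolvent identity and Lemma 5 give
$$\|G^\flat x\|^2\prec n\delta^2,\qquad x^*(G^\flat-G^\circ)y\prec n^{3\varsigma}\delta^2 .$$

Let $\Delta=H-H^\flat$. With probability $1-O(n^{-1+8\varsigma})$, no row contains two large entries. By (1) and the finite diagonal variance, $\max|H_{ij}|\to0$ in probability. Hence $\|\Delta\|\to0$ in probability.

Let $\mathsf E$ be the coordinate projection onto the rows containing large entries. A given index is selected with probability $O(n^{-1+4\varsigma})$, and a given pair with probability $O(n^{-2+8\varsigma})$. By independence,
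$$\mathbb E\|\mathsf EG^\flat x\|^2\prec n^{4\varsigma}\delta^2,\qquad\mathbb E\sum_{i\ne j}|(\mathsf EG^\flat\mathsf E)_{ij}|^2\prec n^{8\varsigma}\delta^2 .$$
The same bounds hold for the adjoint of $G^\flat$. The diagonal entries of $G^\flat$ are bounded with high probability, so $\|\mathsf EG^\flat\mathsf E\|=O_{\mathbb P}(1)$. Now use
$$G-G^\flat=-G^\flat\mathsf E\,\Delta(I+\mathsf EG^\flat\mathsf E\Delta)^{-1}\,\mathsf EG^\flat .$$
It shows that $x^*(G-G^\flat)y$ and $n^{-1}\operatorname{tr}(G-G^\flat)$ are both $o_{\mathbb P}(\delta)$.

Thus $(s,Z)-(s^\circ,Z^\circ)\to0$ in probability at each $w$. Lemma 7 does not use (A4), so $s^\circ$ is tight. Hence $s$ is tight and has the same subsequential limits. Input 1 now gives (A4) for $H^\circ$. Section 6 applies to $H^\circ$, and its conclusion transfers to $H$. ∎

## 8. Adding the spikes

Let $H$ be as in case (i) or (ii), with $E$ the rightmost edge. Then $\mu_1$ is tight. Write $n_-$ for the number of negative eigenvalues of a matrix.

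Let $V=(V_1,V_2)$ be deterministic, with a fixed number of columns and $V^*V\asymp I$. Assume that $\delta V_1^*[\varphi]V_1=\varepsilon I_r$ for a scalar $\varepsilon$; then $\varepsilon\asymp\delta$. Suppose that a self-adjoint matrix $\mathcal Y$, with orthonormal eigenvectors $\mathbf x_k$, satisfies
$$z-\mathcal Y=T\big(z-H-VD(z)V^*\big)T .$$
Here $T>0$ is deterministic, and $D(z)$ is either $D$ or, when $E\asymp1$, $(z/E)D$. The matrix $D$ is deterministic and self-adjoint, and $D,D^{-1}$ are bounded.

**Proposition 10.** *Suppose that*
$$\varepsilon^{-1}(D^{-1}+V^*MV)=\Theta_n\oplus\tilde\Theta_n,\qquad\Theta_n\to\Theta,\qquad\|\tilde\Theta_n^{-1}\|\to0 .$$
*Put $k_0=n_-(\tilde\Theta_n)-n_-(D)$, $\sigma_{k,n}=(\lambda_k(\mathcal Y)-E)/\eta$ and $y_{k,n}=\sqrt{\varepsilon/\eta}\,DV^*T\mathbf x_k$. Then, jointly for finitely many $k$,*
$$\big(\sigma_{k_0+k,n},\ y_{k_0+k,n}\,y_{k_0+k,n}^*\big)\Longrightarrow(\sigma_k,\ y_ky_k^*\oplus0).$$

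*Proof.* With $z=E+\eta w$, let
$$K_n(w)=\varepsilon^{-1}\big(D(z)^{-1}+V^*G(z)V\big)=\Theta_n\oplus\tilde\Theta_n+\varepsilon^{-1}V^*(G-M)V+o(1).$$
Comparing the two Schur complements of $\begin{pmatrix}z-H&V\\V^*&D(z)^{-1}\end{pmatrix}$ gives three identities:

$$\det(z-\mathcal Y)=(\det T)^2\det(z-H)\det(\varepsilon D(z))\det K_n(w), \tag{16}$$

$$\varepsilon D(z)V^*T(z-\mathcal Y)^{-1}TVD(z)=K_n(w)^{-1}-\varepsilon D(z), \tag{17}$$

$$\#\{k:\sigma_{k,n}>w\}=n_-(K_n(w))-n_-(D)\qquad(w>\mu_1). \tag{18}$$

Apply Theorem 2 to the $[\varphi]$-orthonormalization of $V$. By passing to a subsequence and using Skorokhod's theorem, we may assume that almost surely $s\to\mathfrak s$ and $\mu_1\to a_1$. We may also assume that $\varepsilon^{-1}V^*(G-M)V$ converges, with upper left block tending to $-\mathcal G$. These functions are Herglotz and have no poles above $\mu_1$, so the convergence extends to real $w>a_1$.

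Taking a Schur complement in the second block gives, locally uniformly off $\mathbb R$,
$$\frac{\det K_n}{\det\tilde\Theta_n}\to\det(\Theta-\mathcal G),\qquad K_n^{-1}\to(\Theta-\mathcal G)^{-1}\oplus0 .$$
The logarithmic derivative of (16) now yields
$$\sum_k\frac1{\sigma_{k,n}-w}-\frac{\langle m\rangle}\delta\longrightarrow\mathfrak s(w)-\frac d{dw}\log\det(\Theta-\mathcal G(w)).$$
By Lemma 4(b), the poles at the $a_j$ cancel. So the point measure of the $\sigma_{k,n}$ converges vaguely to the simple point measure of the $\sigma_k$.

By Lemma 4(a), there is $w_0>a_1$ with $\mathcal G(w_0)<\Theta$. No $\sigma_k$ lies above $w_0$. For large $n$, $n_-(K_n(w_0))=n_-(\tilde\Theta_n)$, so by (18) exactly $k_0$ of the $\sigma_{k,n}$ lie above $w_0$. Therefore $\sigma_{k_0+k,n}\to\sigma_k$.

Finally, (17) gives
$$\sum_k\frac{y_{k,n}y_{k,n}^*}{w-\sigma_{k,n}}\longrightarrow(\Theta-\mathcal G(w))^{-1}\oplus0 .$$
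The representing matrix measures converge vaguely. For large $n$, a small interval around $\sigma_k$ contains only the eigenvalue $\sigma_{k_0+k,n}$. Its weight therefore converges to the residue $y_ky_k^*\oplus0$. ∎

**Proof of Theorem 3.** At the rightmost edge $m_i\asymp-1$, so $D$ and $D^{-1}$ are bounded. Apply Proposition 10 with $T=I$, $V_1=V$ and $\varepsilon=\delta$. ∎

**Proof of Theorem 1.**

*Model (W).* Take $V=(u_a)$, $D=\operatorname{diag}(d_a)$, $T=I$ and $\varepsilon=N^{-1/3}$ in Proposition 10.

For the other two models, let $\mathcal Y$ be the block linearization of $\Sigma^{1/2}X$ or of $X+P$. Its top eigenvalues are $\sqrt{\lambda_k(Y)}$, with eigenvectors of the form $(x_k,\tilde x_k)/\sqrt2$. By (15), $2E\eta=\kappa/\omega^2$, which is the stated eigenvalue scale.

*Model (C).* Take $T=\Sigma^{1/2}\oplus I$. Let $V$ have columns $(u_a,0)$, and let $D(z)=z\operatorname{diag}(d_a/(1+d_a))$. By (15), $\varepsilon^{-1}=\kappa(1+\kappa)\omega$, and
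$$\varepsilon^{-1}(D^{-1}+V^*MV)=\operatorname{diag}\big(\omega(\kappa/d_a-1)\big).$$
For $a\le r$, the $a$th coordinate of $y_{k,n}$ is $(1+o(1))\sqrt{(1+\kappa)\omega}\;u_a^*x_k$. This gives the claim.

*Model (S).* Take $T=I$. Let $V$ have columns $v_a^\pm=(\sqrt\kappa\,u_a,\pm v_a)/\sqrt2$, with $V_1=(v_a^+)_{a\le r}$. Let $D=\operatorname{diag}(\pm\sqrt{d_a/\kappa})$. Then $V^*MV=-I$ and $\varepsilon^{-1}=2\omega$, so
$$\varepsilon^{-1}(D^{-1}+V^*MV)=\operatorname{diag}\big(2\omega(\pm\sqrt{\kappa/d_a}-1)\big).$$
The entries with a plus sign tend to $\theta_a$. Those with a minus sign tend to $-\infty$, and their contribution to $k_0$ is cancelled by $n_-(D)$.

By Proposition 10, the minus coordinates of $y_{k_0+k,n}$ tend to $0$. We also have $(v_a^++v_a^-)^*\mathbf x_k=\sqrt\kappa\,u_a^*x_k$ and $\varepsilon/\eta=(1+\kappa)\omega/\kappa$. This gives the claim.

*Necessity.* Suppose that (1) fails, and fix a large $K$. Along a subsequence, $N^2\,\mathbb P(|\xi|>K\sqrt N)$ is bounded below. Choose $k_0+1$ disjoint diagonal blocks of the noise matrix, each of size $\asymp N$. With probability bounded below, each block contains an off-diagonal entry of modulus at least $K$. Select one such entry in each block.

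The entries joining selected rows and columns of different blocks are independent of this selection, so they are $o_{\mathbb P}(1)$. In (W), all diagonal entries are $o_{\mathbb P}(1)$ as well. By interlacing, $H$ has $k_0+1$ eigenvalues, or $X$ has $k_0+1$ singular values, that are at least $K-o(1)$.

The deformation in (W) and (C) cannot decrease eigenvalues. In (S), it changes singular values by at most $\|P\|=O(1)$. Taking $K$ large gives
$$\limsup_{N\to\infty}\mathbb P\big(\lambda_{k_0+1}(Y)>\lambda_*+1\big)>0 .\qquad∎$$

## References

[AEK] O. Ajanki, L. Erdős, T. Krüger, *Quadratic vector equations on complex upper half-plane*, Mem. Amer. Math. Soc. (2019).

[AEKS] J. Alt, L. Erdős, T. Krüger, D. Schröder, *Correlated random matrices: band rigidity and edge universality*, Ann. Probab. (2020), arXiv:1804.07744.

[AW] M. Aizenman, S. Warzel, *On the ubiquity of the Cauchy distribution in spectral problems*, Probab. Theory Related Fields (2015).

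[BBP] J. Baik, G. Ben Arous, S. Péché, *Phase transition of the largest eigenvalue for nonnull complex sample covariance matrices*, Ann. Probab. (2005).

[BGS] A. Bykhovskaya, V. Gorin, S. Sodin, *How weak are weak factors? Uniform inference for signal strength in signal plus noise models*, arXiv:2507.18554.

[BH] P. Bourgade, J. Huang, *Loop equations characterize random matrix statistics*, arXiv:2607.07617.

[BKYY] A. Bloemendal, A. Knowles, H.-T. Yau, J. Yin, *On the principal components of sample covariance matrices*, Probab. Theory Related Fields (2016).

[BMP] P. Bourgade, K. Mody, M. Pain, *Optimal local law and central limit theorem for β-ensembles*, Comm. Math. Phys. (2022).

[BV] A. Bloemendal, B. Virág, *Limits of spiked random matrices I*, Probab. Theory Related Fields (2013); *II*, Ann. Probab. (2016).

[BW] Z. Bao, D. Wang, *Eigenvector distribution in the critical regime of BBP transition*, arXiv:2009.13143.

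[BWZ] Z. Bao, D. Wang, Y. Zhu, *Eigenvector distribution of random matrices under critical finite-rank deformations*, arXiv:2605.30779.

[DY] X. Ding, F. Yang, *A necessary and sufficient condition for edge universality at the largest singular values of covariance matrices*, Ann. Appl. Probab. (2018), arXiv:1607.06873.

[FP] D. Féral, S. Péché, *The largest eigenvalue of rank one deformation of large Wigner matrices*, Comm. Math. Phys. (2007); *The largest eigenvalues of sample covariance matrices for a spiked population: diagonal case*, J. Math. Phys. (2009).

[HHW] Y. He, J. Huang, C. Wang, *Extremal eigenvectors of sparse random matrices*, arXiv:2501.16444.

[HKR] Y. He, A. Knowles, R. Rosenthal, *Isotropic self-consistent equations for mean-field random matrices*, Probab. Theory Related Fields (2018).

[K] H.-G. Kwak, *Operator limits of random matrices: edge universality and sharp approximations*, arXiv:2610.35808.

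[KY] A. Knowles, J. Yin, *The isotropic semicircle law and deformation of Wigner matrices*, Comm. Pure Appl. Math. (2013).

[LS] B. Landon, T. Stojimirovic, *Multilevel limits of spiked random matrix corners processes*, arXiv:2608.01531.

[LY] J. O. Lee, J. Yin, *A necessary and sufficient condition for edge universality of Wigner matrices*, Duke Math. J. (2014), arXiv:1206.2251.

[LZ] D.-Z. Liu, G. Zou, *Edge universality for inhomogeneous random matrices*, arXiv:2508.17838.

[Mo] M. Y. Mo, *Rank 1 real Wishart spiked model*, Comm. Pure Appl. Math. (2012).

[P] S. Péché, *The largest eigenvalue of small rank perturbations of Hermitian random matrices*, Probab. Theory Related Fields (2006).
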